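\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\Id}{{\rm Id}}

\begin{document}
\title[The sharp range for $L^p$-cohomology]
{The sharp range of exponents for $L^p$-cohomology of groups of isometries of hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a countable group $\Gamma$ with a non-elementary isometric action on a proper Gromov hyperbolic space has an isometric representation on an $L^p$-space $V$ with $H^1(\Gamma,V)\neq0$ whenever $p>1$ is at least the conformal dimension of the limit set, and we prove that this range is optimal. Lattices in $Sp(n,1)$, $2\le n\le 7$, have the fixed point property on $L^p$-spaces exactly for $p<4n+2$, and lattices in $F_4^{-20}$ have it exactly for $p<22$. For $n\geq 8$ we determine the critical exponent up to four percent.
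\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and let $1<p<\infty$. The group $H^1(\Gamma,V)$ vanishes for all isometric representations on $L^p$-spaces $V$ if and only if $\Gamma$ cannot act on such a space by affine isometries without fixing a point. For $p=2$ this is Kazhdan's property (T). Lattices in simple Lie groups of higher rank have this fixed point property for every $p$ \cite{BFGM07}.

Negative curvature produces cohomology once $p$ is large. This was discovered by Pansu \cite{Pa89a}, and hyperbolic groups are treated in \cite{BP03,Yu05,Ni13,Bo16}. Hamenst\"adt \cite{Ha23} showed that any discrete group acting non-elementarily on a Hadamard manifold of pinched negative curvature has $H^1(\Gamma,V)\neq 0$ for some $L^p$-space $V$ and some $p>1$, and she remarks that the exponent obtained there is not sharp. As in \cite{Ha23}, we call an action on a Gromov hyperbolic space \emph{non-elementary} if its orbits are unbounded and it fixes no boundary point. The action need not be proper.

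By work of Marrakchi and de la Salle \cite{MS23}, there is a \emph{critical exponent} $p_\Gamma\in[0,\infty]$ such that nonzero cohomology occurs for a given $p>1$ precisely if $p\geq p_\Gamma$. Its computation is a problem which goes back to Gromov \cite[\S 6.$D_3$]{Gr93}. The basic test cases are the lattices in the rank one groups with property (T), for which the bounds recorded in \cite{MS23} are $2<p_\Gamma\le 4n+2$ in the case of $Sp(n,1)$. The purpose of this article is to give the theorem of \cite{Ha23} an explicit range of exponents, without any smoothness assumption, and to prove that this range cannot be enlarged.

By the \emph{conformal dimension} of a closed subset of the boundary of a proper hyperbolic space we mean the infimum of the upper box dimensions of the metrics on this set which are quasisymmetrically equivalent to a visual metric. It does not exceed the Ahlfors regular conformal dimension.

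\begin{theo}\label{main}
Let $\Gamma$ be a countable group with a non-elementary isometric action on a proper hyperbolic geodesic metric space, and let $Q$ be the conformal dimension of the limit set. Then for every finite $p>1$ with $p\geq Q$ there is an isometric representation of $\Gamma$ on an $L^p$-space $V$ with $H^1(\Gamma,V)\neq 0$.

If the space is a Hadamard manifold $M$ of curvature at most $-a^2<0$ and of volume entropy $h_{\rm vol}$, then $Q\leq h_{\rm vol}/a$. If moreover the curvature is at least $-b^2$, then $Q\le(\dim M-1)b/a$.
\end{theo}

A lattice in $Sp(n,1)$ or $F_4^{-20}$ acts on the symmetric space, which we normalize to have curvature in $[-4,-1]$. Both the volume entropy and the conformal dimension of the boundary are then equal to $Q=4n+2$ or $Q=22$, respectively \cite{Pa89b}. Our main result is the converse of Theorem \ref{main} for these actions.

\begin{theo}\label{sharp}
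Let $G=Sp(n,1)$ with $n\geq 2$ or $G=F_4^{-20}$, and let $\Gamma$ be a lattice in $G$.
\begin{enumerate}
\item If $G=Sp(n,1)$ and $n\leq 7$ then $p_\Gamma=4n+2$, and if $G=F_4^{-20}$ then $p_\Gamma=22$. In other words, for $p>1$ we have $H^1(\Gamma,V)=0$ for all isometric representations on $L^p$-spaces $V$ if and only if $p<Q$.
\item If $G=Sp(n,1)$ and $n\geq 8$ then
\[0.96\,(4n+2)<p_n:=\frac{22n-4+4\sqrt{10(n-1)(n+8)}}{9}\leq p_\Gamma\leq 4n+2.\]
\end{enumerate}
The same statements hold for the continuous actions of $G$.
\end{theo}

We expect that $p_\Gamma=4n+2$ for all $n\geq2$, but we have not been able to prove this for $n\geq 8$. For example, $p_8=33.98\ldots$, and Remark \ref{limit} explains where the method stops. We know of no earlier example of a group with property (T) whose critical exponent is finite and has been computed.

Theorem \ref{main} is the easier half, and it is close to known results. Exponents above the conformal dimension were obtained for hyperbolic groups in \cite{BP03,Bo16} and for locally compact hyperbolic groups in \cite{CD13}. For proper actions, exponents above a multiple of the growth rate were obtained in \cite{BMV05,CDHL19}. Rank one Lie groups are treated in \cite{Pa89a,CTV08}, and an explicit action of $Sp(n,1)$ at $p=4n+2$ is given in \cite{Nis20}. Some hypothesis on the space is needed by \cite{MO19}. As for Theorem \ref{sharp}, Pansu \cite{Pa89a} showed that the cohomology of the regular representation vanishes for $p\leq Q$. The corresponding statement also holds for $SO(n,1)$, which does not have property (T), so it gives no lower bound for $p_\Gamma$.

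Together, the two theorems restrict all actions of these lattices.

\begin{cor}
Let $\Gamma$ and $Q$ be as in part {\rm (1)} of Theorem \ref{sharp}. The limit set of any non-elementary isometric action of $\Gamma$ on a proper hyperbolic geodesic metric space has conformal dimension at least $Q$. In particular, this holds for the boundary of every infinite hyperbolic quotient of $\Gamma$.
\end{cor}

The proof of Theorem \ref{sharp} is a nonlinear version of the Bochner method. We represent a cocycle by an equivariant family of $q$-harmonic functions $f$ on the symmetric space, for a suitable $q\leq p$. We then construct a vector field from the first two derivatives of $f$ whose divergence is at least a positive multiple of $|\nabla f|^p$. This field is a combination of three terms. For $p=2$, the first two give the Matsushima type formula which underlies superrigidity and property (T) in rank one \cite{Co92,MSY93,Pa98}. The third depends on the quaternionic or octonionic line through $\nabla f$. It is related to Walczak's formula for complementary distributions \cite{Wa90}, and it is what allows us to reach the exponent $Q$. In other settings, $p$-harmonic maps and forms were used for vanishing theorems in \cite{Bo12,DM19,St24}.

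The article is arranged as follows. In Section \ref{compact} we recall the results of \cite{MS23} which we use and prove Theorem \ref{main}. Section \ref{bochner} contains the Bochner inequality, and in Section \ref{harmonic} we construct the $q$-harmonic representatives. Theorem \ref{sharp} is deduced in Section \ref{lattices}. The appendix contains the choice of the coefficients in the Bochner inequality, which is a computation with quadratic forms in two variables.

\section{Actions on compact metric spaces}\label{compact}

In this section we prove Theorem \ref{main}. Throughout, $L^p$-spaces are taken over standard $\sigma$-finite measure spaces, and $c,C$ denote positive constants which may change from line to line. For $1<p<\infty$, a cocycle with values in an isometric representation on an $L^p$-space is a coboundary if and only if it is bounded \cite{BFGM07}.

\begin{theorem}[Marrakchi and de la Salle \cite{MS23}]\label{ms}
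Let $G$ be a second countable locally compact group.
\begin{enumerate}
\item There is $p_G\in[0,\infty]$ such that for $0<p<\infty$, the group $G$ has a continuous affine isometric action with unbounded orbits on an $L^p$-space if and only if $p\geq p_G$. If $G$ has property {\rm (T)} then $p_G>2$, and otherwise $p_G=0$.
\item If $p>p_G$ then there are a measure preserving action of $G$ on a space $(\Omega,\mu)$ and a real function $g\in L^\infty(\Omega)$ such that $\gamma\mapsto \gamma g-g$ is an unbounded cocycle with values in $L^p(\Omega)$.
\item If $G$ has property {\rm (T)} and $p\geq 2$, then every cocycle for the representation on $L^p$ defined by a probability measure preserving action is a coboundary.
\item If $\Gamma$ is a lattice in a connected semisimple Lie group $G$ then $p_\Gamma=p_G$.
\end{enumerate}
\end{theorem}

Let $(\Lambda,d)$ be a compact metric space. For $x\neq x'$ and $y\neq y'$ in $\Lambda$ put
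\[[x,x';y,y']=\frac{d(x,y)\,d(x',y')}{d(x,x')\,d(y,y')}.\]
An action of a group $G$ on $\Lambda$ is \emph{uniformly quasi-M\"obius} if there is a homeomorphism $\eta$ of $[0,\infty)$ with $[gx,gx';gy,gy']\leq\eta([x,x';y,y'])$ for all $g\in G$ and all such quadruples.

\begin{proposition}\label{nonvanishing}
Let $(\Lambda,d)$ be a compact metric space with at least three points and of finite upper box dimension $Q$. Let $G$ be a noncompact second countable locally compact group with a continuous uniformly quasi-M\"obius action on $\Lambda$ which has no fixed point and is proper on the space of distinct triples. If $\Gamma$ is a countable dense subgroup of $G$, then $p_\Gamma\leq\max\{1,Q\}$.
\end{proposition}

For the proof fix distinct points $\xi_1,\xi_2,\xi_3\in\Lambda$ and define
\[r(g)=\min_{i\neq j}d(g\xi_i,g\xi_j).\]
By properness, the sets $\{r\geq c\}\subset G$ are compact. We equip $G$ with a left Haar measure.

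\begin{lemma}\label{integrable}
$r\in L^p(G)$ for every $p>Q$.
\end{lemma}
\begin{proof}
For a ball $B$ of radius $3\epsilon$, let $G(B)$ be the set of $g$ with $r(g)\geq\epsilon$ for which at least two of the points $g\xi_i$ lie in $B$. We claim that the measure of $G(B)$ is bounded independently of $\epsilon$ and $B$.

Let $g,g'\in G(B)$ and put $x_i=g\xi_i$, $y_i=g'\xi_i$, $s=g^{-1}g'$ and $r_0=r(1)$. Suppose that $d(s\xi_i,s\xi_j)<r_0/4$ for some $i\neq j$. Then two of the three base points, say $\xi_a$ and $\xi_b$, have distance at least $r_0/4$ from both $s\xi_i$ and $s\xi_j$. Order the two pairs so that $y_i,x_a\in B$. Since $d(y_j,x_b)\leq d(y_i,y_j)+6\epsilon+d(x_a,x_b)$, we have $[y_i,y_j;x_a,x_b]\leq 48$. Applying $g^{-1}$ gives
\[(r_0/4)^2\leq \eta(48)\,{\rm diam}(\Lambda)\,d(s\xi_i,s\xi_j).\]
Thus in any case $r(s)\geq c$. Hence $G(B)$ lies in a left translate of the compact set $\{r\geq c\}$, which proves the claim.

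Choose $Q'\in(Q,p)$. The set $\{\epsilon\leq r<2\epsilon\}$ is covered by at most $C\epsilon^{-Q'}$ sets $G(B)$. Summation over dyadic values of $\epsilon$ yields the lemma.
\end{proof}

For $g\in G$ choose two points $x(g),x'(g)$ among the $g\xi_i$ at distance $r(g)$.

\begin{lemma}\label{twoofthree}
For a compact set $S\subset G$ there is $C>0$ such that for all $g\in G$ and $s\in S$, at least two of the points $gs\xi_i$ are within distance $Cr(g)$ of $x(g)$.
\end{lemma}
\begin{proof}
Write $x=x(g)$, $x'=x'(g)$, $r=r(g)$, and let $y=gs\xi_i$, $y'=gs\xi_j$ with $i\neq j$. The cross ratio $[s\xi_i,s\xi_j;g^{-1}x,g^{-1}x']$ is bounded in terms of $S$. Therefore
\[d(y,x)\,d(y',x')\leq C_0\,r\,d(y,y')\leq C_0\,r\,\bigl(d(y,x)+r+d(y',x')\bigr).\]
This forces $\min\{d(y,x),d(y',x')\}\leq(3C_0+1)r$. So of any two of the three points, one is within distance $(3C_0+2)r$ of $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonvanishing}]
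If $G$ is not unimodular, then the logarithm of the modular function is a nonzero homomorphism $\Gamma\to\mathbb R$, and $p_\Gamma=0$. So assume that $G$ is unimodular. Then $G$ acts isometrically on $L^p(G)$ by right translations. Let $p>\max\{1,Q\}$.

Choose $g_j\to\infty$ in $G$ such that $x(g_j)$ converges to a point $z$, and choose $\gamma_0\in\Gamma$ with $\gamma_0z\neq z$. Let $F(g)$ be the median of the three numbers $d(z,g\xi_i)$. The median lies between any two of the three numbers, so Lemma \ref{twoofthree} gives $|F(gs)-F(g)|\leq C(s)r(g)$. By Lemma \ref{integrable}, the map $\gamma\mapsto F(\,\cdot\,\gamma)-F$ is a cocycle with values in $L^p(G)$.

If it is a coboundary, there is $\phi\in L^p(G)$ such that $F-\phi$ is invariant under right translation by $\Gamma$. By density, $F-\phi$ is constant almost everywhere. Let $S$ be a compact neighborhood of the identity. As $r(g_j)\to0$, Lemma \ref{twoofthree} shows that
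\[F(g_js)\to 0\quad\text{and}\quad F(\gamma_0g_js)\to d(z,\gamma_0z)>0\]
uniformly in $s\in S$. But the integrals of $|\phi|^p$ over $g_jS$ and over $\gamma_0g_jS$ tend to zero. This is a contradiction, and hence $p_\Gamma\le p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may replace $\Gamma$ by its image in the isometry group. Let $G$ be its closure and let $\Lambda$ be the limit set. Then $G$ is locally compact and not compact, and it has no fixed point in $\Lambda$.

If $\Lambda$ consists of two points, then a subgroup of index two fixes both and contains a loxodromic element. As the space is proper, the Busemann character is a nonzero homomorphism from this subgroup to $\mathbb R$ \cite[Section 3]{CCMT15}. So $\Gamma$ does not have property (T), and $p_\Gamma=0$.

Otherwise $\Lambda$ has at least three points. It is standard that $G$ acts properly on distinct triples, and that the action is uniformly quasi-M\"obius for a visual metric and hence for any quasisymmetrically equivalent one. Proposition \ref{nonvanishing} gives $p_\Gamma\leq\max\{1,Q\}$. The first assertion, including the case $p=Q$, now follows from Theorem \ref{ms}(1).

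For the second assertion we rescale so that $a=1$. Then $e^{-(\xi|\xi')_o}$ is a visual metric on $\partial M$ \cite{Bo95}. Given an $e^{-R}$-separated subset of $\partial M$, the points at distance $R+1$ from $o$ on the corresponding rays are $2$-separated. The unit balls about them are disjoint and have at least Euclidean volume, so their number is at most $C\,{\rm vol}\,B(o,R+2)$. Thus the upper box dimension of $\partial M$ is at most $h_{\rm vol}$. If the curvature is at least $-b^2$, then $h_{\rm vol}\leq(\dim M-1)b$ by volume comparison.
\end{proof}

\section{A Bochner inequality on rank one symmetric spaces}\label{bochner}

In this section $X$ is quaternionic hyperbolic space of quaternionic dimension $n\geq2$ or the octonionic hyperbolic plane, with curvature in $[-4,-1]$. Put
\[(k,m)=(3,4n-4)\quad\text{or}\quad(k,m)=(7,8),\]
respectively, so that $\dim X=1+k+m$ and $Q=m+2k$.

Let $T$ be a tangent space of $X$. A unit vector $e\in T$ determines an orthogonal splitting $T=\mathbb Re\oplus U\oplus W$ into eigenspaces of the Jacobi operator $R(\cdot,e)e$. The eigenvalue is $-4$ on $U$ and $-1$ on $W$, and $\dim U=k$, $\dim W=m$. The space $L=\mathbb Re\oplus U$ is the quaternionic or octonionic line through $e$. For $v\in T$ define a symmetric endomorphism $P_v$ by
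\[R(x,v)v=-|v|^2x+\langle x,v\rangle v-3P_vx.\]
Thus $P_e$ is the orthogonal projection onto $U$. The map $v\mapsto P_v$ is quadratic, and its polarization $P(v,v')$ is a parallel tensor. We have $P_vv=0$ and $\langle P_vx,x\rangle=\langle P_xv,v\rangle$, and therefore
\begin{gather}
P(x,y)z+P(y,z)x+P(z,x)y=0,\label{cyclic}\\
\langle P(x,y)z,z'\rangle=\langle P(z,z')x,y\rangle.\label{pair}
\end{gather}
For a symmetric endomorphism $H$ of $T$ define a symmetric endomorphism $\mathcal P(H)$ by
\[\langle\mathcal P(H)v,v'\rangle=\tr(HP(v,v')).\]
Norms and inner products of linear maps are those of Hilbert and Schmidt.

\begin{lemma}\label{algebra}
There is a space $\mathcal S$ of symmetric endomorphisms of $T$ with the following properties.
\begin{enumerate}
\item $\mathcal P(H)=(k+1)H_+-H$, where $H_+$ is the orthogonal projection of $H$ to $\mathcal S$.
\item For each unit vector $e$, the space $\mathcal S$ is the orthogonal sum of $\mathbb R\,\Id_L$, of a space of endomorphisms of $W$ containing $\Id_W$, and of a space $\{H_y\mid y\in W\}$. Here $H_y$ depends linearly on $y$, maps $L$ into $W$ and $W$ into $L$, and satisfies $H_ye=y$ and $|H_yx|=|y||x|$ for $x\in L$.
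\end{enumerate}
\end{lemma}
\begin{proof}
In the quaternionic case let $J_1,J_2,J_3$ be a standard basis of the quaternionic structure on $T$. Then $P_vx=\sum_a\langle x,J_av\rangle J_av$ and hence $\mathcal P(H)=\sum_aJ_a^{-1}HJ_a$. Take for $\mathcal S$ the symmetric endomorphisms which commute with all $J_a$. Then $4H_+=H+\sum_aJ_a^{-1}HJ_a$, and (2) is the block decomposition of a quaternionic Hermitian matrix.

In the octonionic case write $T=\mathbb O\oplus\mathbb O$, and consider the symmetric endomorphisms $I_0(x,x')=(x,-x')$ and $I(u)(x,x')=(ux',\bar ux)$ for $u\in\mathbb O$. Letting $u$ run through an orthonormal basis gives anticommuting involutions $I_0,\dots,I_8$. Their span is invariant under the isotropy group $Spin(9)$, which is transitive on unit vectors, and for $e=(1,0)$ we have $L=\mathbb O\oplus0$, see \cite{BG72}. So for every unit vector $e$, the projection onto $L$ equals $\frac12(\Id+\sum_a\langle I_ae,e\rangle I_a)$. Subtracting the projection onto $\mathbb Re$, we find
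\[\mathcal P(H)=\tfrac12\Bigl(\tr(H)\,\Id+\sum_a\tr(HI_a)I_a\Bigr)-H.\]
The endomorphisms $\Id,I_0,\dots,I_8$ are orthogonal with squared norm $16$, so (1) holds for their span $\mathcal S$. It suffices to check (2) for $e=(1,0)$, where it holds with $H_y=I(\bar y)$.
\end{proof}

Let $f$ be a smooth function on an open subset of $X$ without critical points. We write
\[v=\nabla f,\quad\rho=|v|,\quad e=v/\rho,\quad H=\nabla v,\quad\tau=\tr H,\]
and note that $\nabla\rho=He$.

\begin{lemma}\label{divergence}
We have
\begin{align*}
\dv(Hv-\tau v)&=|H|^2-\tau^2-(m+4k)\rho^2,\\
\dv(\mathcal P(H)v)&=(k+1)|H_+|^2-|H|^2+k(m+4)\rho^2,\\
\dv\bigl(P_vHv-\tr(HP_v)v\bigr)&=\tr(P_vH^2)-3\langle\mathcal P(H)v,Hv\rangle-\tau\tr(HP_v)-4k\rho^4.
\end{align*}
\end{lemma}
\begin{proof}
We use the Ricci identity $(\nabla_xH)y-(\nabla_yH)x=R(x,y)v$ and an orthonormal basis $(e_i)$ of eigenvectors of $H$, with eigenvalues $\lambda_i$. The first formula is Bochner's, since the Ricci curvature equals $-(m+4k)$.

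By (\ref{pair}), the left hand side of the second formula is
\[\langle\mathcal P(H),H\rangle+\sum_{i,j,l}\langle(\nabla_{e_i}H)e_j,e_l\rangle\,\langle P(e_j,e_l)e_i,v\rangle.\]
The first term is $(k+1)|H_+|^2-|H|^2$. By (\ref{cyclic}), the totally symmetric part of $\nabla H$ does not contribute to the sum. By the Ricci identity, the sum is therefore a quadratic form in $v$ which is invariant under the isotropy group. So it equals $c_0\rho^2$ for a constant $c_0$. To find $c_0$, let $f$ be a Busemann function. Then $H$ has eigenvalues $0,2,1$ on $\mathbb Re,U,W$, and $H_+=\frac{2k}{k+1}\Id_L+\Id_W$. Hence $\mathcal P(H)v=2kv$ has divergence $2k(m+2k)$, while $\langle\mathcal P(H),H\rangle=4k^2-4k+km$. This gives $c_0=k(m+4)$.

For the third formula, (\ref{cyclic}) and (\ref{pair}) give
\[2\sum_iP(He_i,v)e_i=-\sum_i\lambda_iP_{e_i}v=-\mathcal P(H)v.\]
Consequently
\begin{align*}
\dv(P_vHv)&=-\langle\mathcal P(H)v,Hv\rangle+\tr(P_vH^2)+\sum_i\langle(\nabla_{e_i}H)v,P_ve_i\rangle,\\
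\dv(\tr(HP_v)v)&=2\langle\mathcal P(H)v,Hv\rangle+\tau\tr(HP_v)+\sum_i\langle(\nabla_vH)e_i,P_ve_i\rangle.
\end{align*}
The difference of the two sums is $\sum_i\langle R(e_i,v)v,P_ve_i\rangle=-4k\rho^4$.
\end{proof}

We next decompose $H$ with respect to $T=\mathbb Re\oplus U\oplus W$. Write
\[He=he+u+w\qquad(h\in\mathbb R,\ u\in U,\ w\in W).\]
Write the diagonal blocks of $H$ on $U$ and on $W$ as
\[\frac sk\Id_U+S_0\qquad\text{and}\qquad\frac tm\Id_W+D_0+D_1,\]
where $S_0,D_0,D_1$ are trace free, $D_0\in\mathcal S$ and $D_1\perp\mathcal S$. Let $N:U\to W$ be the remaining block. It can be written uniquely as $N=H_y|_U+N_0$, where $y\in W$ and $N_0$ is orthogonal to $H_x|_U$ for all $x\in W$. By Lemma \ref{algebra} we have $\langle H,H_x\rangle=2\langle w+ky,x\rangle$ and $|H_x|^2=2(k+1)|x|^2$, so that
\[H_+=\frac{h+s}{k+1}\Id_L+\frac1{k+1}H_{w+ky}+\frac tm\Id_W+D_0.\]
We obtain
\begin{equation}\label{blocks}
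\begin{aligned}
|H|^2&=h^2+\frac{s^2}k+\frac{t^2}m+2|u|^2+|S_0|^2+2|w|^2+2k|y|^2\\
&\qquad+2|N_0|^2+|D_0|^2+|D_1|^2,\\
(k+1)|H_+|^2&=(h+s)^2+2|w+ky|^2+(k+1)\Bigl(\frac{t^2}m+|D_0|^2\Bigr),\\
\tr(P_eH^2)&=\frac{s^2}k+|u|^2+|S_0|^2+k|y|^2+|N_0|^2,\\
\mathcal P(H)e&=se-u+ky.
\end{aligned}
\end{equation}

Fix numbers $2\leq q\leq p$. A function $f\in W^{1,q}_{\rm loc}$ is \emph{$q$-harmonic} if it is a weak solution of $\dv(|\nabla f|^{q-2}\nabla f)=0$. Where $f$ is smooth and $\rho>0$, this means that
\begin{equation}\label{gauge}
\tau=-(q-2)h,\qquad\text{or equivalently}\qquad t=-s-(q-1)h.
\end{equation}
Consider the vector fields
\[\Theta_1=\rho^{p-2}(Hv-\tau v),\quad\Theta_2=\rho^{p-2}\mathcal P(H)v,\quad\Theta_3=\rho^{p-4}\bigl(P_vHv-\tr(HP_v)v\bigr).\]

\begin{lemma}\label{weighted}
If {\rm (\ref{gauge})} holds, then
\begin{gather*}
\dv\Theta_1=\rho^{p-2}\bigl(\mathcal B_1-(m+4k)\rho^2\bigr),\qquad
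\dv\Theta_2=\rho^{p-2}\bigl(\mathcal B_2+k(m+4)\rho^2\bigr),\\
\dv\Theta_3=\rho^{p-2}\bigl(\mathcal B_3-4k\rho^2\bigr),
\end{gather*}
where
\begin{align*}
\mathcal B_1&=(q-1)(p-q+1)h^2+\frac{s^2}k+\frac{t^2}m+p|u|^2+|S_0|^2\\
&\qquad+p|w|^2+2k|y|^2+2|N_0|^2+|D_0|^2+|D_1|^2,\\
\mathcal B_2&=phs+\frac{k-1}ks^2+\frac{kt^2}m-p|u|^2-|S_0|^2\\
&\qquad+k(p+2)\langle w,y\rangle+2k(k-1)|y|^2-2|N_0|^2+k|D_0|^2-|D_1|^2,\\
\mathcal B_3&=-(p-q+1)hs+\frac{s^2}k+p|u|^2+|S_0|^2-3k\langle w,y\rangle+k|y|^2+|N_0|^2.
\end{align*}
\end{lemma}
\begin{proof}
Since $\nabla\rho=He$, Lemma \ref{divergence} gives the three formulas with
\begin{align*}
\mathcal B_1&=|H|^2-\tau^2+(p-2)(|He|^2-h\tau),\\
\mathcal B_2&=(k+1)|H_+|^2-|H|^2+(p-2)\langle He,\mathcal P(H)e\rangle,\\
\mathcal B_3&=\tr(P_eH^2)-3\langle He,\mathcal P(H)e\rangle-s\tau+(p-4)(|u|^2-hs).
\end{align*}
Now insert (\ref{blocks}), (\ref{gauge}) and $\langle He,\mathcal P(H)e\rangle=hs-|u|^2+k\langle w,y\rangle$.
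\end{proof}

For real numbers $\alpha,\beta,\sigma$ put $\Theta=\alpha\Theta_1+\beta\Theta_2-\sigma\Theta_3$. Then
\begin{equation}\label{combined}
\dv\Theta=\rho^{p-2}\mathcal B+\kappa\rho^p,\qquad\kappa=-(m+4k)\alpha+k(m+4)\beta+4k\sigma,
\end{equation}
where
\begin{align*}
\mathcal B&=(\alpha-\beta-\sigma)(p|u|^2+|S_0|^2)+(2\alpha-2\beta-\sigma)|N_0|^2\\
&\qquad+(\alpha+k\beta)|D_0|^2+(\alpha-\beta)|D_1|^2+\Phi(w,y)+\Psi(h,s)
\end{align*}
and
\begin{align}
\Phi&=\alpha p|w|^2+k\bigl((p+2)\beta+3\sigma\bigr)\langle w,y\rangle+k\bigl(2\alpha+2(k-1)\beta-\sigma\bigr)|y|^2,\label{Phi}\\
\Psi&=\alpha(q-1)(p-q+1)h^2+\bigl(p\beta+(p-q+1)\sigma\bigr)hs\label{Psi}\\
&\qquad+\frac{\alpha+(k-1)\beta-\sigma}k\,s^2+\frac{\alpha+k\beta}m\bigl(s+(q-1)h\bigr)^2.\notag
\end{align}

\begin{definition}\label{admissible}
A pair $(p,q)$ with $2\leq q\leq p$ is \emph{admissible} for $X$ if there are $\alpha,\beta,\sigma$ such that
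\begin{enumerate}
\item $\alpha\geq\beta>0$ and $\alpha>\beta+\sigma$,
\item the quadratic forms $\Phi$ and $\Psi$ are positive definite,
\item $\kappa>0$.
\end{enumerate}
\end{definition}

With such coefficients we have $\mathcal B\geq0$, and hence $\dv\Theta\geq\kappa\rho^p$. Admissible pairs are constructed in the appendix.

To pass to weak solutions we use the following standard facts \cite{DB83,To84}. A $q$-harmonic function is of class $C^1$, and it is smooth on the open set $\{\rho>0\}$. For concentric balls $B\subset 2B$ we have
\begin{equation}\label{interior}
\sup_B|\nabla f|\leq C\inf_{a\in\mathbb R}\|f-a\|_{L^q(2B)},
\end{equation}
where $C$ depends only on $X$, $q$ and the radius. A H\"older norm of $\nabla f$ on $B$ satisfies the same bound, so that a limit in $L^q_{\rm loc}$ of $q$-harmonic functions is $q$-harmonic. We extend $\Theta$ by zero to $\{\rho=0\}$.

\begin{proposition}\label{inequality}
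Let $(p,q)$ be admissible, with coefficients as in Definition \ref{admissible}, and let $f$ be $q$-harmonic on $X$. Then $\int_B|\Theta|\leq C\int_{2B}\rho^p$ for every ball $B$, with $C$ independent of $f$, and
\[\kappa\int_X\zeta\rho^p\leq-\int_X\langle\Theta,\nabla\zeta\rangle\]
for every nonnegative $\zeta\in C_c^\infty(X)$.
\end{proposition}
\begin{proof}
Let $\chi$ be a smooth nondecreasing function which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and put $\chi_\epsilon=\chi(\rho/\epsilon)$. Then $\zeta\chi_\epsilon$ is smooth, with compact support in $\{\rho>0\}$. As $2\le q\le p$, we have $\mathcal B_1\geq|H|^2$. Moreover
\[\langle\Theta_1,\nabla\chi_\epsilon\rangle=\epsilon^{-1}\chi'(\rho/\epsilon)\rho^{p-1}\bigl(|He|^2+(q-2)h^2\bigr)\geq0.\]
Integration of $\dv(\zeta^2\chi_\epsilon\Theta_1)$ therefore yields
\[\int\zeta^2\chi_\epsilon\rho^{p-2}|H|^2\leq(m+4k)\int\zeta^2\rho^p+C\int\zeta|\nabla\zeta|\chi_\epsilon\rho^{p-1}|H|.\]
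We absorb the last term by the Cauchy Schwarz inequality and let $\epsilon\to0$ to get
\begin{equation}\label{caccioppoli}
\int_{\{\rho>0\}}\zeta^2\rho^{p-2}|H|^2\leq C\int(\zeta^2+|\nabla\zeta|^2)\rho^p.
\end{equation}
Since $|\Theta|\leq C\rho^{p-1}|H|$, the first assertion follows.

Integration of $\dv(\zeta\chi_\epsilon\Theta)$ gives
\[\kappa\int\zeta\chi_\epsilon\rho^p\leq-\int\chi_\epsilon\langle\Theta,\nabla\zeta\rangle+C\int_{\{\epsilon\leq\rho\leq2\epsilon\}}\zeta\rho^{p-2}|H|^2.\]
By (\ref{caccioppoli}) and dominated convergence, the last integral tends to zero with $\epsilon$. This proves the second assertion.
\end{proof}

\section{Harmonic representatives for cocycles}\label{harmonic}

In this section $\Gamma$ is a torsion free cocompact lattice in $Sp(n,1)$, $n\geq2$, or in $F_4^{-20}$. It acts freely on $X$ and has property (T) \cite{BHV08}. We are given a measure preserving action of $\Gamma$ on a space $(\Omega,\mu)$, and we assume that \emph{no invariant subset of $\Omega$ has finite positive measure}.

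Let $Z=\Gamma\backslash(X\times\Omega)$. As a measure space, $Z$ is $\mathcal D\times\Omega$ for a bounded Borel fundamental domain $\mathcal D\subset X$. We view functions and vector fields on $Z$ as $\Gamma$-invariant measurable objects on $X\times\Omega$. All functions are real valued, and all derivatives are taken in the variable $x\in X$. A ball $B\subset X$ meets only finitely many translates of $\mathcal D$, so
\begin{equation}\label{local}
\int_{B\times\Omega}|\phi|\leq C_B\int_Z|\phi|.
\end{equation}
Let $W^{1,r}(Z)$ be the space of all $\phi\in L^r(Z)$ such that $\phi(\cdot,\omega)\in W^{1,r}_{\rm loc}(X)$ for almost every $\omega$ and $\nabla\phi\in L^r(Z)$.

\begin{lemma}\label{poincare}
For $r\geq2$ there is $C>0$ with $\|\phi\|_r\leq C\|\nabla\phi\|_r$ for all $\phi\in W^{1,r}(Z)$.
\end{lemma}
\begin{proof}
Let first $r=2$. As $L^2(\Omega)$ has no nonzero invariant vector, property (T) provides a finite set $S\subset\Gamma$ such that $\|g\|_2\leq C\max_{\gamma\in S}\|\gamma g-g\|_2$ for all $g\in L^2(\Omega)$. Let $g(\omega)$ be the mean of $\phi(\cdot,\omega)$ over $\mathcal D$. Then $g(\gamma^{-1}\omega)$ is its mean over $\gamma\mathcal D$. Apply the Poincar\'e inequality on a ball which contains $\mathcal D$ and $S\mathcal D$, and integrate over $\Omega$ using (\ref{local}). This bounds $\|\phi-g\|_{L^2(\mathcal D\times\Omega)}$ and $\|\gamma g-g\|_2$, $\gamma\in S$, by $C\|\nabla\phi\|_2$, which proves the case $r=2$. In general apply this case to $|\phi|^{r/2}$ and use H\"older's inequality.
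\end{proof}

For $q=p$, the following proposition is a direct minimization of the energy. The case $q<p$ is needed for the octonionic plane.

\begin{proposition}\label{representative}
Let $2\leq q\leq p$, and let $f_0$ be a function on $Z$ which is smooth in $x$ and satisfies $\nabla f_0\in L^p(Z)$. Then there is $\phi\in L^p(Z)$ such that for $f=f_0+\phi$, the function $f(\cdot,\omega)$ is $q$-harmonic on $X$ for almost every $\omega$, and $\nabla f\in L^p(Z)$.
\end{proposition}
\begin{proof}
Put $F=\nabla f_0$, $A(\xi)=|\xi|^{q-2}\xi$, $q'=q/(q-1)$ and $r=p/(q-1)\geq q'$. Then $A(F)\in L^r(Z)$. We use the following elementary facts, valid for $q\geq2$. The function
\[I(\xi)=\tfrac1q|F+\xi|^q-\tfrac1q|F|^q-\langle A(F),\xi\rangle\]
is convex and comparable to $|\xi|^q+|F|^{q-2}|\xi|^2$. Its gradient $A(F+\xi)-A(F)$ has norm at most $C(|\xi|^{q-1}+|F|^{q-2}|\xi|)$. Finally,
\begin{equation}\label{monotone}
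\langle A(\xi)-A(\xi'),\xi-\xi'\rangle\geq c|\xi-\xi'|^q.
\end{equation}

\emph{Step 1: an auxiliary equation.} Let $\mathcal W$ be the space of all $\phi\in W^{1,q}(Z)$ for which the norm $\|\nabla\phi\|_q+\||F|^{(q-2)/2}\nabla\phi\|_2$ is finite. By Lemma \ref{poincare}, it is a reflexive Banach space. For a vector field $E\in L^{q'}(Z)$, the functional $\phi\mapsto\int_Z\bigl(I(\nabla\phi)+\langle E,\nabla\phi\rangle\bigr)$ on $\mathcal W$ is strictly convex, continuous and coercive. Its minimizer $\phi_E$ satisfies
\begin{equation}\label{euler}
\int_Z\langle A(F+\nabla\phi_E)-A(F)+E,\nabla\psi\rangle=0\quad\text{for all }\psi\in\mathcal W.
\end{equation}
Note that $\phi_E=0$ for $E=0$.

\emph{Step 2: an estimate in $L^p$.} We claim that for $E,E'\in L^{q'}(Z)\cap L^r(Z)$,
\begin{equation}\label{stability}
\|\phi_E-\phi_{E'}\|_p^{q-1}\leq C\|E-E'\|_r.
\end{equation}
Put $\psi=\phi_E-\phi_{E'}$ and $\psi_\ell=\min\{|\psi|,\ell\}$ for $\ell>0$. The function $\theta(a)=\int_0^a\min\{|b|,\ell\}^{p-q}\,db$ is Lipschitz, so $\theta(\psi)\in\mathcal W$. Test the two equations (\ref{euler}) with $\theta(\psi)$ and subtract. By (\ref{monotone}),
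\[c\int_Z\psi_\ell^{p-q}|\nabla\psi|^q\leq\int_Z\psi_\ell^{p-q}|E-E'||\nabla\psi|.\]
Two applications of H\"older's inequality give
\[\int_Z\psi_\ell^{p-q}|\nabla\psi|^q\leq C\int_Z\psi_\ell^{p-q}|E-E'|^{q'}\leq C\|\psi_\ell\|_p^{p-q}\|E-E'\|_r^{q'}.\]
By Lemma \ref{poincare} for $\psi_\ell^{p/q}\in W^{1,q}(Z)$, the left hand side is at least $c\|\psi_\ell\|_p^p$. This norm is finite since $\psi_\ell$ is bounded and lies in $L^q(Z)$. Thus $\|\psi_\ell\|_p^q\leq C\|E-E'\|_r^{q'}$ with $C$ independent of $\ell$, and (\ref{stability}) follows as $\ell\to\infty$.

\emph{Step 3: passage to the limit.} Exhaust $\Omega$ by an increasing sequence of sets $\Omega_j$ of finite measure. Let $E_j$ be the vector field on $Z$ which equals $A(F)$ on $\mathcal D\times\Omega_j$ and vanishes on the rest of $\mathcal D\times\Omega$. Then $E_j\in L^{q'}(Z)\cap L^r(Z)$, and $E_j\to A(F)$ in $L^r(Z)$. By (\ref{stability}), the functions $\phi_j=\phi_{E_j}$ converge in $L^p(Z)$ to a function $\phi$. After passing to a subsequence, $\phi_j(\cdot,\omega)\to\phi(\cdot,\omega)$ in $L^p_{\rm loc}(X)$ for almost every $\omega$.

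For $\eta\in C_c^\infty(X)$ and a set $\Omega'\subset\Omega$ of finite measure, the function
\[(x,\omega)\mapsto\sum_{\gamma\in\Gamma}\eta(\gamma x)1_{\Omega'}(\gamma\omega)\]
lies in $\mathcal W$. Insert it into (\ref{euler}), and let $\Omega'$ vary and $\eta$ run through a countable dense family. We find that for almost every $\omega$, the field $A(F+\nabla\phi_j)-A(F)+E_j$ is weakly divergence free on $X\times\{\omega\}$. Given $\omega$ and a ball $B$, we have $E_j=A(F)$ on $B\times\{\omega\}$ for all large $j$, since $B$ meets only finitely many translates of $\mathcal D$. For these $j$, the function $(f_0+\phi_j)(\cdot,\omega)$ is $q$-harmonic on $B$. Hence the limit $f(\cdot,\omega)$ is $q$-harmonic on $X$.

Finally, let $B$ be a ball containing $\mathcal D$. By (\ref{interior}) and the Poincar\'e inequality on $2B$,
\[\sup_{B}|\nabla f(\cdot,\omega)|^p\leq C\int_{2B}\bigl(|\phi|^p+|F|^p\bigr)(x,\omega)\,dx.\]
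Integration over $\Omega$ and (\ref{local}) show that $\nabla f\in L^p(Z)$.
\end{proof}

\section{Lattices in rank one Lie groups}\label{lattices}

We now combine the results of the last two sections. Let $G$ be $Sp(n,1)$ with $n\geq2$ or $F_4^{-20}$, and let $X$ be its symmetric space.

\begin{theorem}\label{vanishing}
If $(p,q)$ is admissible for $X$, then $p_G\geq p$.
\end{theorem}
\begin{proof}
Choose a torsion free cocompact lattice $\Gamma$ in $G$. By Theorem \ref{ms}(4) it suffices to show that $p_\Gamma\geq p$, so assume that $p>p_\Gamma$. By Theorem \ref{ms}(2), there are a measure preserving action of $\Gamma$ on $(\Omega,\mu)$ and a real function $g\in L^\infty(\Omega)$ such that $b(\gamma)=\gamma g-g$ is an unbounded cocycle with values in $L^p(\Omega)$.

Write $\Omega=\Omega'\sqcup\Omega''$, where $\Omega'$ is a countable union of invariant sets of finite measure and $\Omega''$ has no invariant subset of finite positive measure. If $\Omega'$ is not null, it carries a positive integrable invariant function. The representation on $L^p(\Omega')$ is then isometrically conjugate to one defined by a probability measure preserving action. By Theorem \ref{ms}(3), the restriction of $b$ to $\Omega'$ is bounded. So we may assume that $\Omega=\Omega''$, which is the setting of Section \ref{harmonic}.

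Choose a nonnegative function $\zeta\in C_c^\infty(X)$ with $\sum_\gamma\zeta\circ\gamma=1$, and define a function on $Z$ by
\[f_0(x,\omega)=\sum_{\gamma\in\Gamma}\zeta(\gamma x)g(\gamma\omega)=g(\omega)+\sum_{\gamma\in\Gamma}\zeta(\gamma x)\,b(\gamma^{-1})(\omega).\]
Only finitely many $\gamma$ contribute for $x\in\mathcal D$. Hence $f_0-g\in L^p(\mathcal D\times\Omega)$ and $\nabla f_0\in L^p(Z)$. Let $f=f_0+\phi$ be given by Proposition \ref{representative}. We use the representative of $f$ which is continuous in $x$. It is measurable and invariant, being the limit of averages over small balls.

Form $\rho$ and $\Theta$ for each of the $q$-harmonic functions $f(\cdot,\omega)$. Their construction commutes with isometries of $X$, so they are defined on $Z$. We have $\rho\in L^p(Z)$, and $\Theta\in L^1(Z)$ by Proposition \ref{inequality} and (\ref{local}). Integrating the inequality of Proposition \ref{inequality} over $\Omega$ and summing over the translates of $\mathcal D$, we get
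\[\kappa\int_Z\rho^p=\kappa\int_{X\times\Omega}\zeta\rho^p\leq-\int_{X\times\Omega}\langle\Theta,\nabla\zeta\rangle=-\int_Z\Bigl\langle\Theta,\nabla\sum_\gamma\zeta\circ\gamma\Bigr\rangle=0.\]
As $\kappa>0$, it follows that $f(x,\omega)=g_0(\omega)$ for an invariant function $g_0$ on $\Omega$. Since $f-g\in L^p(\mathcal D\times\Omega)$, we have $g-g_0\in L^p(\Omega)$. Then $b(\gamma)=\gamma(g-g_0)-(g-g_0)$ is bounded, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Theorem \ref{ms}(4), all lattices in $G$ have critical exponent $p_G$. Theorem \ref{main}, applied to the action of a lattice on $X$, gives $p_G\leq m+2k=Q$. Theorem \ref{vanishing} and Proposition \ref{coefficients} give $p_G\geq Q$ in case (1) and $p_G\geq p_n$ in case (2). The numerical bound for $p_n$ is (\ref{numerical}).
\end{proof}

\begin{proof}[Proof of the Corollary]
If the limit set has conformal dimension $Q'$, then $Q=p_\Gamma\leq\max\{1,Q'\}$ by Theorems \ref{main} and \ref{sharp}. An infinite hyperbolic quotient of $\Gamma$ has property (T), so it is not virtually cyclic, and its action on a Cayley graph is non-elementary.
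\end{proof}

\begin{remark}\label{limit}
The coefficients in the appendix are dictated by an extremal case. Let $p=Q$ and suppose that $y=-w$, that $|w|=\rho$ and that all other components of $H$ vanish. Then all three divergences in Lemma \ref{weighted} are zero. So $\mathcal B\geq0$ and $\kappa\geq0$ can hold at $p=Q$ only if $\kappa=0$ and $\Phi$ is a multiple of $|w+y|^2$. These conditions determine $(\alpha,\beta,\sigma)$ up to scale. In the quaternionic case, the coefficient of $|D_1|^2$ is then a positive multiple of $7-n$. Thus for $n\geq8$, no combination of $\Theta_1,\Theta_2,\Theta_3$ reaches the exponent $4n+2$, whatever the choice of $q$.
\end{remark}

\appendix
\section{Choice of the coefficients}

In this appendix we only use Definition \ref{admissible} and the explicit expressions (\ref{combined}), (\ref{Phi}) and (\ref{Psi}). By the determinant of a quadratic form $Ah^2+Bhs+Cs^2$ we mean $AC-B^2/4$, and similarly for $\Phi$.

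\begin{proposition}\label{coefficients}
\begin{enumerate}
\item In the quaternionic case with $2\leq n\leq7$, the pair $(p,p)$ is admissible for all $p<4n+2$ sufficiently close to $4n+2$.
\item In the octonionic case, the pair $(p,21)$ is admissible for all $p<22$ sufficiently close to $22$.
\item In the quaternionic case with $n\geq8$, the pair $(p,p)$ is admissible for all $p<p_n$ sufficiently close to $p_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
It suffices to find coefficients which satisfy the first two conditions of Definition \ref{admissible} and $\kappa=0$. A small increase of $\sigma$ preserves these two conditions and makes $\kappa$ positive.

In cases (1) and (2) we take, respectively,
\[(\alpha,\beta,\sigma)=(3n+12,\ 5n-2,\ 8+8n-4n^2)\quad\text{and}\quad(\alpha,\beta,\sigma)=(105,17,84).\]
In both cases $\kappa=0$. In case (1),
\[\alpha-\beta=14-2n\geq0,\quad\alpha-\beta-\sigma=2(n-1)(2n-3)>0,\quad k\beta-\alpha=12n-18>0.\]
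In case (2) these three numbers are $88$, $4$ and $14$. So the first condition holds. In both cases we also have
\[k\bigl(2\alpha+2(k-1)\beta-\sigma\bigr)=\alpha Q,\qquad k\bigl((Q+2)\beta+3\sigma\bigr)=2\alpha Q.\]
For $p=Q-\epsilon$ this gives
\[\Phi=\alpha(Q-\epsilon)|w|^2+(2\alpha Q-k\beta\epsilon)\langle w,y\rangle+\alpha Q|y|^2.\]
The determinant equals $\epsilon\alpha Q(k\beta-\alpha)-k^2\beta^2\epsilon^2/4$, so $\Phi$ is positive definite for small $\epsilon>0$.

By continuity, it is enough to check that $\Psi$ is positive definite at $p=Q$. In case (1), with $q=p=4n+2$,
\begin{align*}
\Psi&=3(n+4)(4n+1)h^2+(16n^2+10n+4)hs+\frac{n(4n+5)}3s^2\\
&\qquad+\frac{3(3n+1)}{2(n-1)}\bigl(s+(4n+1)h\bigr)^2.
\end{align*}
The determinant of $Ah^2+Bhs+Cs^2+E(s+ah)^2$ is $AC-B^2/4+E(A-Ba+Ca^2)$. Here
\begin{align*}
AC-B^2/4&=-48n^4+8n^3+44n^2-4,\\
E(A-Ba+Ca^2)&=4(3n+1)(4n+1)(2n-3)(n+1).
\end{align*}
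The sum is $8(3n+1)(2n^3-5n-2)$, which is positive for $n\geq2$. In case (2), with $p=22$ and $q=21$,
\[\Psi=4200h^2+542hs+\tfrac{123}7s^2+28(s+20h)^2=15400h^2+1662hs+\tfrac{319}7s^2,\]
and the determinant is $701800-831^2=11239>0$. (For $q=22$ it would be $-4288$, which is the reason for allowing $q<p$.) This proves (1) and (2).

In case (3) take $(\alpha,\beta,\sigma)=(3,3,2-2n)$. Then $\kappa=0$, the first condition holds, and
\[\Phi=3\bigl(p|w|^2+3(p+4-2n)\langle w,y\rangle+(2n+16)|y|^2\bigr).\]
This form is positive definite if and only if
\[9p^2-(44n-8)p+36(n-2)^2<0.\]
The polynomial on the left has two distinct real roots, and the larger one is $p_n$. At $p=4n+2$ it is increasing and takes the value $4(n-7)^2$. Together with $(n-1)(n+8)\geq(n+2)^2$, this gives
\begin{equation}\label{numerical}
0.96\,(4n+2)<\frac{22n-4+4\sqrt{10}\,(n+2)}9\leq p_n<4n+2\qquad(n\geq8).
\end{equation}

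Put $\nu=n-1$ and $a=(p-1)/\nu$. By (\ref{numerical}), we have $3\leq a\leq5$ for $p$ close to $p_n$. With $q=p$,
\[\Psi=3a(1+a)\nu\,h^2+\bigl((3a-2)\nu+6a+3\bigr)hs+\Bigl(\frac{2\nu+9}3+\frac3\nu\Bigr)s^2.\]
Four times its determinant equals
\[(20a-a^2-4)\nu^2+(42a+12)\nu-9,\]
which is positive for $3\leq a\leq5$. This proves (3).
\end{proof}

\end{document}
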